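\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{questionintro}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\MT}{MT}
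\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Vect}{Vect}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Alt}{{\textstyle\bigwedge}}

\title{Finite-dimensional $E_6$-motives and the generalized Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kimura's finite-dimensionality conjecture and Voisin's conjecture on zero-cycles for all abelian \'etale covers of the Fano surface of a smooth cubic threefold. If the cubic is very general and the degree of the cover has no small prime factor, we prove the generalized Hodge and Bloch conjectures for all powers of the cover, whose Mumford--Tate group is a form of $\GSp_{10}\times E_6^r$. The main point is that triangles of lines satisfy the adjoint identity of the Albert algebra modulo rational equivalence.
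\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three conjectures predict that the algebraic cycles on a smooth complex projective variety are governed by its cohomology. According to Kimura and O'Sullivan, its Chow motive is finite-dimensional \cite{Kim05,AK02}. According to Grothendieck's generalized Hodge conjecture, a Hodge substructure of coniveau $c$ is supported in codimension $c$ \cite{Gro69}. According to the generalized Bloch conjecture, such a piece of the motive carries no cycles of dimension less than $c$. Much of the evidence for these statements comes from curves and abelian varieties, where Abel's theorem provides rational equivalences and the invariant theory of the classical groups provides cycles. This suggests a test in which neither tool is available:

\begin{questionintro}
Can the three conjectures be proved for all powers of a variety whose Mumford--Tate group has an exceptional simple factor?
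\end{questionintro}

It is essential here to include the powers. On a surface the generalized Hodge conjecture reduces to the Lefschetz theorem on $(1,1)$-classes, but on its powers it concerns every tensor construction on the cohomology, starting with $\Alt^{p_g+1}\rH^2$. We answer the question affirmatively for infinitely many ten-dimensional families of surfaces of general type, the exceptional factors being of type $E_6$.

\subsection{Main result}

Let $Y\subset\bbP^4$ be a smooth complex cubic threefold and $F$ the surface of lines on $Y$. The Albanese morphism embeds $F$ in the abelian fivefold $A=\Alb(F)$. For an isogeny $p\colon A'\to A$ of degree $d$ we consider the surface
\[ X\;:=\;p^{-1}(F). \]
Since $\rH_1(F,\bbZ)$ is torsion free \cite{Col82}, these are exactly the connected abelian \'etale covers of $F$. Their invariants are $q(X)=5$ and $p_g(X)=6d+4$.

We write $\frh(X)$ for the contravariant Chow motive, $\one(-1)$ for the Lefschetz motive, and $\CH_i(M)=\Hom(M,\one(-i))$ for the Chow groups of a motive $M$. In the introduction all coefficients are rational. A motive is \emph{finite-dimensional} if it is a sum $M^+\oplus M^-$ with $\Alt^mM^+=0$ and $\Sym^mM^-=0$ for some $m$. A Hodge structure has \emph{coniveau at least $c$} if all of its Hodge types $(a,b)$ satisfy $a,b\ge c$.

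\begin{maintheorem}
For every smooth cubic threefold $Y$ and every connected abelian \'etale cover $X\to F$, the following holds:
\begin{enumerate}
\item The motive $\frh(X)$ is finite-dimensional.\smallskip
\item If $m>p_g(X)$ and $z_1,\dots,z_m\in\CH_0(X)$ have degree zero and trivial Albanese image, then
\[ \sum_{\sigma\in\frS_m}\sgn(\sigma)\,z_{\sigma(1)}\times\cdots\times z_{\sigma(m)}=0\quad\text{in }\CH_0(X^m). \]
\end{enumerate}
Moreover, there is an integer $n_0>2$ such that if $Y$ is very general and the degree $d$ has no prime factor less than $n_0$, then for all $m,c\ge0$:
\begin{enumerate}\setcounter{enumi}{2}
\item Every rational Hodge substructure of $\rH^k(X^m,\bbQ)$ of coniveau at least $c$ vanishes on the complement of a closed algebraic subset of codimension $c$.\smallskip
\item If the cohomology of a direct summand $M$ of $\frh(X^m)$ has coniveau at least $c$, then $\CH_i(M)=0$ for all $i<c$.\smallskip
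\item The Mumford--Tate group of $X$ becomes isomorphic over $\bbC$ to $\GSp_{10}\times E_6^{(d-1)/2}$. If $d>1$, then $\frh(X)$ is not of abelian type.
\end{enumerate}
\end{maintheorem}

Here $E_6$ is the simply connected group, and a motive is \emph{of abelian type} if it lies in the thick tensor subcategory generated by abelian varieties and Tate twists. Statement (2) is Voisin's conjecture \cite{Voi96} for $X$. Statement (3) includes the usual Hodge conjecture for all powers of $X$.

The hypothesis on $d$ enters only through the monodromy theorem of Kr\"amer, Litt and Maculan \cite{KLM26}, and $n_0$ is their constant, which is not explicit. Statements (1) and (2) do not depend on that theorem. We do not treat nonabelian covers of $F$, and the three conjectures remain open in general.

\subsection{Previous work}

To our knowledge, statements (1)--(4) are new for every nontrivial cover of the Fano surface of a very general cubic to which they apply. The closest earlier results are the following.

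\begin{itemize}
\item \emph{Finite-dimensionality.} Kimura \cite{Kim05} proved it for curves, and hence for all motives of abelian type. The case $X=F$ is due to Laterveer \cite{Lat17a} and Diaz \cite{Dia16}, and we use it. Laterveer \cite[rem.~2.5]{Lat17b} pointed out that the known examples were all of abelian type. This is also true of the recent families of K3 surfaces in \cite{FF26,Gu26}, and of the surfaces with $p_g=0$, for which a proof of Bloch's conjecture is given in the preprint \cite{OAI26}.\smallskip

\item \emph{Coniveau.} Hazama \cite{Haz94} and Abdulali \cite{Abd97} proved the generalized Hodge conjecture for the powers of many abelian varieties by comparing Hodge levels with highest weights. Vial \cite{Via20} combined this with finite-dimensionality to obtain the conjectures of Bloch and Voisin in that setting. Section~\ref{sec:level} applies their strategy to the group $E_6$.\smallskip

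\item \emph{Cubic threefolds and $E_6$.} Kr\"amer \cite{Kra16} showed that the Tannaka group of $F\subset A$ for the convolution of perverse sheaves is $E_6$; the link between coplanar lines and the cubic invariant goes back to that work. Kr\"amer, Litt and Maculan \cite{KLM26} proved that the cohomology of $F$, twisted by a character of large order, has monodromy group $E_6$. Both results concern cohomology, and statement (5) is a short deduction from the second one.\smallskip

\item \emph{The adjoint identity.} The cubic forms satisfying this identity were classified by Springer \cite{Spr62}, and in arbitrary dimension by Racine \cite{Rac72}. We include a proof of the version that we need. The identity is studied as a relation among tensors in \cite[ch.~18]{Cvi08}; see \cite{Ros96} for the analogous treatment of composition algebras.
\end{itemize}

\subsection{Ideas of the proof}

With complex coefficients, $\frh(X)(1)$ is the sum of $\frh(F)(1)$ and of motives $V_\chi$ of rank $27$, indexed by the nontrivial characters of the Galois group. We have to show that $\Alt^{28}V_\chi=0$. This is a rational equivalence on $X^{56}$, which we deduce from a rational equivalence on $X^5$.

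The triples of coplanar lines define a cubic form on $V_\chi$. We show that one fiber of the morphism
\[ F^5\to A,\qquad (x_1,x_2,x_3,x_4,y)\mapsto x_1+x_2+x_3+x_4-y, \]
has exactly seven irreducible components, all built from such triples. Twisting by $\chi$ kills the class of a whole fiber. The resulting relation among the seven components is the polarized form of the identity $x^{\#\#}=N(x)x$ of the Albert algebra. As in the work of de Cataldo and Migliorini on semismall maps \cite{dCM04}, topology suffices to find this relation because the cycles involved have the same dimension as the fiber that supports them.

Over a field, a space with an irreducible cubic form satisfying this identity has dimension at most $27$, ultimately because of Hurwitz's theorem. We transport this bound to Chow motives by applying it to the residue fields of the ring of polynomial functions on a sum of copies of $V_\chi$ and its dual. The use of such auxiliary algebras in a tensor category follows Deligne \cite{Del02} and O'Sullivan \cite{OSu05}.

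Finally, the Hodge cocharacter of $V_\chi$ is the highest coroot of $E_6$. Because of this, an irreducible representation with Hodge types between $(\ell,-\ell)$ and $(-\ell,\ell)$ already occurs in a tensor product of $\ell$ copies of $V_\chi$ or its dual. This gives the statements about coniveau.

\section{A criterion for finite-dimensionality}\label{sec:criterion}

In this section we show that an identity in five variables can force an exterior power to vanish. No geometry is involved.

\subsection{Cubic structures}

Let $\cC$ be a $\bbC$-linear pseudo-abelian rigid symmetric tensor category with $\End(\one)=\bbC$. We write multilinear morphisms using variables, and we denote the pairing between an object and its dual, in either order, by $\langle-,-\rangle$.

\begin{definition}\label{def:cubic}
A \emph{cubic structure} on an object $V$ consists of two symmetric morphisms $n\colon V^{\otimes3}\to\one$ and $n\colon(V^\vee)^{\otimes3}\to\one$ with the following property. Define products $V\otimes V\to V^\vee$ and $V^\vee\otimes V^\vee\to V$ by $\langle a\times b,c\rangle=n(a,b,c)$. Then
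\begin{equation}\label{eq:S}
\begin{split}
(a\times b)\times(c\times d)&+(a\times c)\times(b\times d)+(a\times d)\times(b\times c)\\
&=n(b,c,d)\,a+n(a,c,d)\,b+n(a,b,d)\,c+n(a,b,c)\,d,
\end{split}
\end{equation}
both as morphisms $V^{\otimes4}\to V$ and as morphisms $(V^\vee)^{\otimes4}\to V^\vee$.
\end{definition}

When $V$ is a vector space, we call the cubic form $N(x)=\frac16n(x,x,x)$ on $V$ the \emph{norm}.

\begin{theorem}\label{thm:criterion}
Let $V$ be an object of $\cC$ with a cubic structure, and let $H\colon\cC\to\Vect(\bbC)$ be a $\bbC$-linear symmetric tensor functor. Assume the following:
\begin{enumerate}
\item the space $H(V)$ has dimension $27$ and its norm is an irreducible polynomial,\smallskip
\item every morphism $u\colon V^{\otimes m}\to\one$ with $H(u)\ne0$ has a right inverse.
\end{enumerate}
Then $\Alt^{28}V=0$.
\end{theorem}

We first prove a bound over fields, then a lemma on Schur functors, and then combine the two.

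\subsection{Cubic pairs over a field}

Let $K$ be an algebraically closed field of characteristic zero. A \emph{cubic pair} over $K$ consists of vector spaces $J^+$ and $J^-$ of arbitrary dimension, a bilinear pairing between them, and symmetric bilinear products $J^\pm\times J^\pm\to J^\mp$. We require that $n(a,b,c):=\langle a\times b,c\rangle$ is symmetric and that \eqref{eq:S} holds, on both $J^+$ and $J^-$. The pair is \emph{nondegenerate} if both radicals of the pairing vanish.

Put $x^\#=\frac12x\times x$ and $N(x)=\frac16n(x,x,x)$. Identifying variables in \eqref{eq:S} gives
\begin{align}
x^{\#\#}&=N(x)\,x,\label{eq:A1}\\
x^\#\times(x\times y)&=N(x)\,y+\langle x^\#,y\rangle\,x,\label{eq:A2}\\
x^\#\times(y\times z)+(x\times y)\times(x\times z)&=n(x,y,z)\,x+\langle x^\#,z\rangle\,y+\langle x^\#,y\rangle\,z.\label{eq:A3}
\end{align}
In this subsection $\{i,j,k\}=\{1,2,3\}$.

\begin{proposition}\label{prop:peirce}
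Let $(J^+,J^-)$ be a nondegenerate cubic pair. Suppose that $N$ restricts to a nonzero squarefree form on some two-dimensional subspace of $J^+$. Then there are $e_i\in J^+$ and $f_i\in J^-$ with $\langle e_i,f_i\rangle=1$, and a decomposition
\[ J^+=Ke_1\oplus Ke_2\oplus Ke_3\oplus C_1\oplus C_2\oplus C_3, \]
such that $x\mapsto f_i\times(e_i\times x)$ is the projection onto $Ke_j\oplus Ke_k\oplus C_i$. Moreover, one of the following holds:
\begin{enumerate}[(a)]
\item Two of the $C_i$ vanish, and $N$ is a product of a linear and a quadratic form.\smallskip
\item The $C_i$ have a common dimension $1$, $2$, $4$ or $8$, and $N$ is the determinant of Hermitian $3\times3$ matrices over the composition algebra of that dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a frame.} Choose $e,x\in J^+$ such that $N(e)=1$ and $N(x-te)$ has three distinct roots $t_1,t_2,t_3$. The polynomial $(x-te)^\#$ is quadratic in $t$ with leading coefficient $e^\#$. By Lagrange interpolation, $e^\#=f_1+f_2+f_3$ with $f_i$ a multiple of $(x-t_ie)^\#$. From \eqref{eq:A1} we get $f_i^\#=0$ and
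\[ n(f_1,f_2,f_3)=N(e^\#)=\tfrac13\langle e^{\#\#},e^\#\rangle=N(e)^2=1. \]
Put $e_i=f_j\times f_k$. Then $\langle e_i,f_i\rangle=1$ and $\langle e_i,f_j\rangle=0$, and \eqref{eq:A3} with $x=f_k$ gives $e_i\times e_j=f_k$ and $e_i^\#=0$. So the situation is now symmetric in $J^+$ and $J^-$, and each statement below has a mirror image.

\smallskip
\emph{Step 2: the decomposition.} Let $J_0^+$ be the orthogonal of $f_1,f_2,f_3$ and $J_0^-$ that of $e_1,e_2,e_3$. The symmetry of $n$ shows that $e_i\times J_0^+\subset J_0^-$. Apply \eqref{eq:A2} to $x=\sum s_ie_i$ and $y\in J_0^+$, and compare the coefficients of the monomials in the $s_i$. This gives
\begin{equation}\label{eq:peirce}
\sum_if_i\times(e_i\times y)=y,\qquad f_i\times(e_j\times y)=0.
\end{equation}
Put $C_i=f_i\times J_0^-$ and $D_i=e_i\times J_0^+$. By \eqref{eq:peirce} and its mirror image,
\[ J_0^+=C_1\oplus C_2\oplus C_3,\qquad C_i=\{y\in J_0^+ : e_j\times y=e_k\times y=0\}, \]
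and $e_i\times-\colon C_i\to D_i$ is bijective with inverse $f_i\times-$. The assertion about projections follows.

We have $\langle C_i,D_j\rangle=0$, so the pairing between $C_i$ and $D_i$ is nondegenerate. Hence the quadratic forms
\[ q_i(y)=-\langle y^\#,e_i\rangle\ \text{ on }C_i,\qquad q_i(w)=-\langle w^\#,f_i\rangle\ \text{ on }D_i \]
are nondegenerate. The map $y\mapsto y^*:=-e_i\times y$ is an isometry $C_i\to D_i$. If we write $q_i(u,w)=q_i(u+w)-q_i(u)-q_i(w)$, then $\langle y,w\rangle=q_i(y^*,w)$.

\smallskip
\emph{Step 3: the products.} Let $y\in C_1$. We claim that
\begin{equation}\label{eq:square}
y^\#=-q_1(y)f_1.
\end{equation}
The element $w=y^\#+q_1(y)f_1$ lies in $J_0^-$. Apply \eqref{eq:A3} to $(y,e_j,e_k)$. One of $y\times e_j$ and $y\times e_k$ vanishes, and $n(y,e_j,e_k)=0$, so $f_i\times y^\#$ is in the span of $e_1,e_2,e_3$. The same then holds for $f_i\times w$, which also lies in $J_0^+$. Thus $f_i\times w=0$ for all $i$, and $w=0$ by the mirror image of \eqref{eq:peirce}.

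Now let $z\in C_2$. Then $y\times z\in J_0^-$, since each $e_i$ annihilates $y$ or $z$. Identity \eqref{eq:S} for $(e_2,e_3,y,z)$ reduces to $f_1\times(y\times z)=0$, and similarly $f_2\times(y\times z)=0$. Therefore $y\times z\in D_3$. Applying \eqref{eq:A3} to $(y,z,z)$ and to $(y,e_1,z)$, and using \eqref{eq:square}, we obtain
\begin{equation}\label{eq:composition}
q_3(y\times z)=q_1(y)\,q_2(z),\qquad y^*\times(y\times z)=q_1(y)\,z.
\end{equation}
By symmetry, $y\times(y^*\times w)=q_1(y)w$ for $w\in D_3$. So $y\times-\colon C_2\to D_3$ is bijective whenever $q_1(y)\ne0$. All of this remains true after permuting the indices.

\smallskip
\emph{Step 4: the norm.} The preceding formulas show that, for $y_i\in C_i$,
\[ N\Bigl(\sum s_ie_i+\sum y_i\Bigr)=s_1s_2s_3-\sum s_iq_i(y_i)+q_3(y_1\times y_2,\,y_3^*). \]
If $C_2=C_3=0$, this is divisible by $s_1$, and we are in case (a). Otherwise we may assume, after renumbering, that $C_1$ and $C_2$ are nonzero. Choose $a\in C_1$ and $b\in C_2$ with $q_1(a)=q_2(b)=1$. Identify $C_1$, $C_2$ and $C_3$ with $D_3$ through the isometries $-\times b$, $a\times-$ and $y\mapsto y^*$. Then $\times$ makes $D_3$ an algebra with unit $a\times b$, and $q_3$ is multiplicative by \eqref{eq:composition}. By Hurwitz's theorem, which needs no finiteness hypothesis \cite{Kap53}, this is the composition algebra of dimension $1$, $2$, $4$ or $8$. After conjugating the third coordinate, the displayed formula is the usual one for the determinant.
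\end{proof}

\begin{corollary}\label{cor:field}
Let $(J^+,J^-)$ be a cubic pair over $K$.
\begin{enumerate}
\item If there are $x_1,\dots,x_r\in J^+$ such that $N(t_1x_1+\dots+t_rx_r)$ is an irreducible polynomial, then the pairing has rank at most $27$.\smallskip
\item Suppose that the pair is nondegenerate, that $\dim J^+=27$, and that
\begin{equation}\label{eq:trace}
\tr\bigl(x\mapsto w\times(a\times x)\bigr)=10\,\langle a,w\rangle\qquad\text{for all }a\in J^+,\ w\in J^-.
\end{equation}
Then $N$ is the determinant of the Albert algebra. In particular it is irreducible.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The forms $n$ vanish as soon as one argument lies in a radical of the pairing. So the structure descends to the quotients by the radicals, and we may assume that the pair is nondegenerate. An irreducible cubic form has squarefree restriction to a general two-dimensional subspace. Thus Proposition~\ref{prop:peirce} applies, and case (a) is excluded.

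(2) If $N$ were zero or had a repeated factor, it would depend on at most two variables. There would then be some $a\ne0$ with $a\times J^+=0$, contradicting \eqref{eq:trace}. So Proposition~\ref{prop:peirce} applies, and \eqref{eq:trace} for $(e_i,f_i)$ gives $2+\dim C_i=10$ for every $i$.
\end{proof}

\subsection{Schur functors}

For a partition $\lambda$ we denote by $S_\lambda$ the associated Schur functor.

\begin{lemma}\label{lem:schur}
Let $V\in\cC$ have categorical dimension $27$. If $S_\lambda(V)=0$ for a partition $\lambda$ with at most $28$ rows, then $\Alt^{28}V=0$.
\end{lemma}

\begin{proof}
Put $m=|\lambda|$, and let $\nu$ be obtained from $\lambda$ by removing the box in row $i$ and column $j$. Choose primitive idempotents $e_\lambda\in\bbC[\frS_m]$ and $e_\nu\in\bbC[\frS_{m-1}]$ for these partitions with $e_\lambda=e_\nu e_\lambda e_\nu$.

For an object of dimension $t$, the partial trace over the last tensor factor is induced by a map of $\bbC[\frS_{m-1}]$-bimodules $\bbC[\frS_m]\to\bbC[\frS_{m-1}]$ that depends polynomially on $t$. This map sends $e_\lambda$ to a multiple of $e_\nu$. Evaluating on $\bbC^t$ for large integers $t$, we see from the hook content formula that the multiple is $t+j-i$ times a nonzero constant. Hence $S_\lambda(V)=0$ implies $S_\nu(V)=0$, unless $27+j-i=0$.

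In the first $28$ rows, the only box with $27+j-i=0$ is $(28,1)$. If $\lambda$ had fewer than $28$ rows, we could remove all boxes and conclude that $\one=0$. So $\lambda$ has $28$ rows, and we can remove all boxes outside the first column.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Put $U=U_1\oplus U_2$, where $U_1=V^{\oplus27}$ and $U_2=V^{\oplus28}\oplus(V^\vee)^{\oplus28}$. For $M\in\cC$ let
\[ \Gamma(M)=\bigoplus_{m\ge0}\Hom(\Sym^mU,M), \]
the space of ``polynomial maps from $U$ to $M$''. We regard its elements of degree $m$ as $\frS_m$-invariant morphisms $U^{\otimes m}\to M$. The tensor product followed by symmetrization gives natural maps $\Gamma(M)\otimes\Gamma(M')\to\Gamma(M\otimes M')$, which are associative, unital and symmetric.

Consequently $R=\Gamma(\one)$ is a commutative $\bbC$-algebra, and $J^+=\Gamma(V)$ and $J^-=\Gamma(V^\vee)$ are $R$-modules. The pairing and the cubic structure induce $R$-multilinear operations on these modules which satisfy \eqref{eq:S}. So for every homomorphism from $R$ to an algebraically closed field $K$, the spaces $J^\pm\otimes_RK$ form a cubic pair. The projections of $U$ onto its summands are elements
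\[ x_1,\dots,x_{27}\in J^+,\qquad z_1,\dots,z_{28}\in J^+,\qquad w_1,\dots,w_{28}\in J^-. \]

The products of a linear and a quadratic form make up a closed cone in the space of cubic forms in $27$ variables. By hypothesis (1), there is a homogeneous polynomial $\Phi$ which vanishes on this cone but not at the norm of $H(V)$, written in some basis. Define two elements of $R$ by
\[ f=\Phi\bigl(N(t_1x_1+\dots+t_{27}x_{27})\bigr),\qquad D=\det\bigl(\langle z_i,w_j\rangle\bigr)_{1\le i,j\le28}. \]
If the image of $f$ in $K$ is nonzero, then the image of $D$ is zero by Corollary~\ref{cor:field}(1). Thus $fD$ lies in every prime ideal of $R$, and
\[ f^kD^k=0\qquad\text{for some }k\ge1. \]

The element $f^k$ is a morphism $\Sym^aU_1\to\one$ and $D^k$ is a morphism $\Sym^bU_2\to\one$, for suitable $a$ and $b$. On the summand $\Sym^aU_1\otimes\Sym^bU_2$ of $\Sym^{a+b}U$, their product is a nonzero rational multiple of $f^k\otimes D^k$. Now $H(f^k)$ is a polynomial function on $H(V)^{27}$ that does not vanish at the chosen basis. Since $U_1^{\otimes a}$ is a sum of copies of $V^{\otimes a}$, hypothesis (2) provides a right inverse of $f^k$. Composing $f^k\otimes D^k=0$ with it gives $D^k=0$.

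Put $m=28k$. The element $D^k$ has degree $k$ in each $z_i$ and in each $w_j$. Its full polarization is a morphism $V^{\otimes m}\otimes(V^\vee)^{\otimes m}\to\one$ which is a linear combination of contractions, with coefficients independent of $V$ and $\cC$. It is therefore adjoint to the action on $V^{\otimes m}$ of a universal element $\xi\in\bbC[\frS_m]$, and we have shown that this action is zero.

On the other hand, $\xi$ acts nontrivially on $(\bbC^{28})^{\otimes m}$, because the function $D^k$ is nonzero for the vector space $\bbC^{28}$. By Schur--Weyl duality, the two-sided ideal generated by $\xi$ contains the block of a partition $\lambda$ with at most $28$ rows. Hence $S_\lambda(V)=0$. Since $\dim V=\dim H(V)=27$, Lemma~\ref{lem:schur} concludes the proof. \qed

\section{Triangles of lines on a cubic threefold}\label{sec:triangles}

\subsection{Main results}

From now on Chow groups, motives and cohomology have complex coefficients unless otherwise indicated, and $H$ denotes the Betti realization. Let $X=p^{-1}(F)$ be as in the introduction, and let $G=\ker(p)$ be its Galois group over $F$. We decompose
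\[ \frh(X)(1)=\bigoplus_{\chi}V_\chi \]
according to the characters of $G$. The trivial character contributes $\frh(F)(1)$. The diagonal of $X$ defines a symmetric perfect pairing on $\frh(X)(1)$, which identifies $V_\chi^\vee$ with $V_{\bar\chi}$.

Every nontrivial $\mathscr L\in\operatorname{Pic}^0(F)$ has $h^0=h^1=0$ and $h^2=6$; see \cite[lemma~3.3]{KLM26}. As the topological Euler characteristic of $F$ is $27$, Hodge theory shows that for $\chi\ne1$ the space $H(V_\chi)$ is contained in $\rH^2(X)(1)$ and has Hodge numbers
\begin{equation}\label{eq:hodge}
h^{1,-1}=6,\qquad h^{0,0}=15,\qquad h^{-1,1}=6.
\end{equation}
The goal of this section is the following result.

\begin{theorem}\label{thm:cubic}
For every smooth cubic threefold $Y$ and every $\chi\ne1$, the Chow motive $V_\chi$ has a cubic structure whose Betti realization satisfies \eqref{eq:trace}.
\end{theorem}

The cubic structure comes from the variety of triangles $T\subset F^3$, the closure of the set of triples of distinct coplanar lines. The Abel--Jacobi map identifies $A$ with the intermediate Jacobian of $Y$ \cite{CG72}, and all plane sections of $Y$ are rationally equivalent. So the sum $x_1+x_2+x_3\in A$ is constant on $T$. We translate $F$ so that
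\[ x_1+x_2+x_3=0\quad\text{on }T. \]
This does not change $X$ up to $G$-equivariant isomorphism. Consider the scheme-theoretic fiber
\[ \Sigma=s^{-1}(0)\qquad\text{of}\qquad s\colon F^5\to A,\quad(x_1,x_2,x_3,x_4,y)\mapsto x_1+x_2+x_3+x_4-y. \]
It contains the closed subsets
\begin{align*}
W_4&=\{(x_1,x_2,x_3)\in T,\ y=x_4\},\\
Z_{12|34}&=\{(x_1,x_2,u),\ (x_3,x_4,v),\ (u,v,y)\in T\text{ for some }u,v\in F\}.
\end{align*}
Permuting $x_1,\dots,x_4$ yields four subsets $W_i$ and three subsets $Z_{ij|kl}$.

We call $Y$ \emph{generic} if it has an equation whose coefficients are algebraically independent over $\bbQ$.

\begin{theorem}\label{thm:seven}
If $Y$ is generic, then $\Sigma$ is generically reduced of pure dimension five, and its irreducible components are the seven subsets $W_i$ and $Z_{ij|kl}$.
\end{theorem}

\subsection{The variety of triangles}

Let $Y$ be generic. We use the following classical facts, for which we refer to \cite{CG72} and \cite[ch.~5]{Huy23}.
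\begin{enumerate}[(F1)]
\item There is an identification $\bbP(T_0A)=\bbP^4$ under which $\bbP(T_xF)$ is the line $x$, for every $x\in F$.\smallskip
\item The closure $I\subset F\times F$ of the set of pairs of distinct meeting lines is an irreducible divisor. Its fibers $C_x\subset F$ are curves with $C_x^2=5$ and $K_F\cdot C_x=15$.\smallskip
\item Each hyperplane section of $Y$ contains only finitely many lines, and $A$ is simple.
\end{enumerate}
Only (F3) uses genericity. A hyperplane section is a normal cubic surface, so it has finitely many lines unless it is a cone, and a general cubic has no such section. The simplicity of $A$ follows from the Zariski density of the monodromy in $\Sp_{10}$ \cite{Bea86}.

Since $x_3=-x_1-x_2$ on $T$, the projection to any two factors is an isomorphism $T\simeq I$. So $T$ is an irreducible Gorenstein threefold, stable under $\frS_3$. Each projection $T\to F$ is flat, because $I$ is a Cartier divisor containing no fiber.

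\begin{lemma}\label{lem:ten}
Let $T_x\subset F\times F$ be the fiber of the first projection $T\to F$ at $x$. Then $I\cdot T_x=-10$.
\end{lemma}

\begin{proof}
We view $T_x$ as a fiber of a flat morphism $I\simeq T\to F$, so that $\omega_I$ restricts to the dualizing sheaf of $T_x$. Both projections map $T_x$ isomorphically onto $C_x$. Adjunction on $F\times F$ and on $F$ gives
\[ I\cdot T_x=\deg\omega_{T_x}-K_{F\times F}\cdot T_x=(C_x^2+K_F\cdot C_x)-2K_F\cdot C_x=-10.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:distinct}
The seven subsets $W_i$ and $Z_{ij|kl}$ have pure dimension five, and no two of them have a common component. The fiber product $T\times_FT\times_FT$ defining $Z_{12|34}$ is generically reduced and embeds in $F^5$.
\end{lemma}

\begin{proof}
The $W_i\simeq T\times F$ are irreducible of dimension five and pairwise distinct.

The fiber product embeds in $F^5$ because $u=-x_1-x_2$ and $v=-x_3-x_4$. It is flat over the copy of $T$ with coordinates $(u,v,y)$, and its fiber is $C_u\times C_v$, with coordinates $(x_1,x_3)$. For general $(u,v,y)$ this fiber is reduced. So the fiber product is generically reduced of pure dimension five.

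On $Z_{12|34}$ both $(x_1,x_2)$ and $(x_3,x_4)$ lie in $I$. At a general point of $W_i$ the line $x_i$ meets none of the three other $x_j$. Hence $W_i\not\subset Z_{12|34}$.

It remains to compare $Z_{12|34}$ with $Z_{13|24}$, on which $(x_1,x_3)\in I$. The lines meeting two distinct lines $v,x_1$ all lie in one hyperplane: their span if they are skew, and the tangent hyperplane of $Y$ at their common point otherwise. By (F3), the set $C_v\cap C_{x_1}$ is therefore finite for $x_1\ne v$. So $I\cap(C_u\times C_v)$ has dimension at most one, and $Z_{12|34}\cap Z_{13|24}$ has dimension at most four.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:seven}}

By (F1), the differential of $s$ fails to be surjective exactly when the five lines lie in a common hyperplane. The hyperplanes form a $\bbP^4$, so by (F3) this locus has dimension at most four. Every component of $\Sigma$ has dimension at least $10-5=5$, so $s$ is smooth at its generic point. Thus $\Sigma$ is generically reduced of pure dimension five. By Lemma~\ref{lem:distinct}, it suffices to show that $\Sigma$ has at most seven components, that is, $\dim\rH^{10}(\Sigma)\le7$.

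We use the convolution of perverse sheaves on $A$. Let $\delta_F=\bbC_F[2]$, and let $\delta_0$ be the skyscraper sheaf of rank one at the origin. Then
\[ \mathscr K:=Rs_*\bbC[10]=\delta_F*\delta_F*\delta_F*\delta_F*\delta_{-F}. \]
By the decomposition theorem \cite{BBD82}, this is a sum of shifts of simple perverse sheaves. We need three results.
\begin{itemize}
\item Call a perverse sheaf \emph{negligible} if its Euler characteristic is zero. A convolution of perverse sheaves has negligible perverse cohomology in all nonzero degrees. Modulo negligible objects, $\delta_F$ generates a semisimple neutral Tannakian category with unit $\delta_0$, in which the dual of $\delta_F$ is $\delta_{-F}$ \cite[th.~13.2]{KW15}.\smallskip
\item On a simple abelian variety, a simple negligible perverse sheaf is a shifted local system \cite[prop.~10.1]{KW15}.\smallskip
\item The Tannaka group of $\delta_F$ contains $E_6$, and $\delta_F$ corresponds to an irreducible representation $\mathbf{27}$ of this subgroup. This is \cite[th.~2]{Kra16}; the derived group of the identity component does not depend on the translate of $F$.
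\end{itemize}
By (F3) and the first two results we can write
\[ \mathscr K\simeq\delta_0^{\oplus r}\oplus\mathscr P\oplus\mathscr K', \]
where $\mathscr K'$ is a sum of shifted local systems and $\mathscr P$ is a sum of simple perverse sheaves different from $\delta_0$. By the third result, $r$ is at most the dimension of the space of $E_6$-invariants in $\mathbf{27}^{\otimes4}\otimes\mathbf{27}^\vee$. The decompositions (see \cite[ch.~18]{Cvi08})
\begin{align*}
\mathbf{27}\otimes\mathbf{27}^\vee&=\mathbf1\oplus\mathbf{78}\oplus\mathbf{650},\\
\mathbf{27}^{\otimes3}&=\mathbf1\oplus\mathbf{78}^{\oplus2}\oplus\mathbf{650}^{\oplus3}\oplus\mathbf{2925}\oplus\mathbf{3003}\oplus\mathbf{5824}^{\oplus2}
\end{align*}
show that $r\le1+2+3=6$.

A simple perverse sheaf with support of positive dimension has stalks only in negative degrees. So the stalk of $\mathscr H^0(\mathscr P)$ vanishes both at $0$ and at a general point $a\in A$. Since $\mathscr H^0(\mathscr K')$ is locally constant, proper base change gives
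\[ \dim\rH^{10}(\Sigma)=r+\dim\rH^{10}(s^{-1}(a)). \]

The fiber $s^{-1}(a)$ is smooth of dimension five, and we claim that it is connected. Perverse sheaves on $A$ have no cohomology sheaf in degree $-10$, so $s_*\bbC=\mathscr H^{-10}(\mathscr K')$ is locally constant. The finite part of the Stein factorization of $s$ is therefore \'etale. It is trivial because $\pi_1(F^5)\to\pi_1(A)$ is surjective. Hence $\dim\rH^{10}(\Sigma)=r+1\le7$. \qed

\subsection{Proof of Theorem~\ref{thm:cubic}}

Suppose first that $Y$ is generic. Put $M=\frh(X)(1)$, so that $\CH_m(X^m)=\Hom(M^{\otimes m},\one)$. Let
\[ \widetilde T=\{(x_1,x_2,x_3)\in X^3 : x_1+x_2+x_3=0\text{ in }A',\ (px_1,px_2,px_3)\in T\}. \]
This is an \'etale cover of $T$, and its class is a symmetric morphism $\tau\colon M^{\otimes3}\to\one$. Let $\mu\colon M\otimes M\to M$ be adjoint to $\tau$.

The cycle $\widetilde T$ is invariant under the elements $(g_1,g_2,g_3)\in G^3$ with sum zero. So $\tau$ vanishes on $V_{\chi_1}\otimes V_{\chi_2}\otimes V_{\chi_3}$ unless the three characters agree. In particular $\mu$ maps $V_\chi\otimes V_\chi$ to $V_{\bar\chi}$. Fix $\chi\ne1$, put $V=V_\chi$, and define
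\begin{equation}\label{eq:def-n}
n=\tau\ \text{ on }V^{\otimes3},\qquad n=-|G|^{-1}\tau\ \text{ on }(V^\vee)^{\otimes3}.
\end{equation}

\smallskip
\emph{The adjoint identity.} Let $\tilde s\colon X^5\to A'$ be given by the same formula as $s$, and let $\widetilde\Sigma=\tilde s^{-1}(0)$. This is an \'etale cover of $\Sigma$. By Theorem~\ref{thm:seven}, the class $\tilde s^*[0]\in\CH_5(X^5)$ is the sum of the preimages in $\widetilde\Sigma$ of the seven components, each with multiplicity one. We restrict this equality to the summand $V^{\otimes4}\otimes V^\vee$ of $M^{\otimes5}$, with variables $(a,b,c,d,w)$.

For $g\in G$ we have $[g]=[0]$ in $\CH_0(A')$. Indeed, $[g]$ has finite order for the Pontryagin product, and it is unipotent by Bloch's theorem \cite{Blo76}. So $\tilde s^*[0]$ is invariant under the action of $G$ on the first factor of $X^5$. Since $\chi\ne1$, its restriction to $V^{\otimes4}\otimes V^\vee$ is zero.

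The preimage of $Z_{12|34}$ is $\widetilde T\times_X\widetilde T\times_X\widetilde T$. By Lemma~\ref{lem:distinct} this intersection is proper and generically reduced. Its class is therefore the composite correspondence $\tau(\mu(a,b),\mu(c,d),w)$.

The preimage of $W_4$ is the disjoint union of the translates of $\widetilde T\times\Delta_X$ by the elements $(g,0,0,0,g)$ with $g\in G$. These elements act trivially on $V^{\otimes4}\otimes V^\vee$. So this preimage contributes $|G|\,\tau(a,b,c)\langle d,w\rangle$.

Summing over the three pairings of $a,b,c,d$ and over the four choices of a distinguished variable, we obtain
\begin{equation}\label{eq:relation}
\sum\tau\bigl(\mu(a,b),\mu(c,d),w\bigr)=-|G|\sum\tau(a,b,c)\,\langle d,w\rangle.
\end{equation}
With the normalization \eqref{eq:def-n}, this is \eqref{eq:S} for $V$. The relation \eqref{eq:relation} for $\bar\chi$, multiplied by $|G|^{-2}$, is \eqref{eq:S} for $V^\vee$.

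\smallskip
\emph{The trace identity.} The contraction of $\tau$ with itself along two factors is the class in $\CH_2(X\times X)$ obtained by intersecting the conditions $(x,u,v)\in\widetilde T$ and $(x',u,v)\in\widetilde T$ in $X^4$ and projecting to $(x,x')$. These conditions force $x=x'$. So the class is supported on the diagonal and equals $\beta[\Delta_X]$ for some number $\beta$.

Intersecting with $\{x\}\times X$ shows that $\beta=\widetilde I\cdot\widetilde T_x$. Here $\widetilde I\subset X\times X$ is the isomorphic image of $\widetilde T$, which is the full preimage of $I$, and the fiber $\widetilde T_x$ is an \'etale cover of $T_{p(x)}$ of degree $|G|$. Lemma~\ref{lem:ten} gives $\beta=-10|G|$. By \eqref{eq:def-n}, the contraction of the two forms $n$ along two factors is therefore $10\langle-,-\rangle$. In cohomology this is \eqref{eq:trace}.

\smallskip
\emph{Specialization.} Now let $Y=\{f=0\}$ be any smooth cubic. Choose a cubic form $f'$ whose coefficients are algebraically independent over the field generated by those of $f$, and consider the cubic $f+tf'$ over $\bbC[[t]]$. Its Fano scheme is smooth and projective over $\bbC[[t]]$. The \'etale cover $X\to F$ extends to this scheme together with the action of $G$, because the base is henselian.

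Under an isomorphism $\overline{\bbC((t))}\simeq\bbC$, the geometric generic fiber becomes a generic cubic, to which the preceding arguments apply. The specialization maps on Chow groups commute with intersection products and with pullback and pushforward along the projections \cite[\S20.3]{Ful98}. So the two forms $n$ specialize to forms on $V_\chi$ and $V_\chi^\vee$ that satisfy \eqref{eq:S} and the same contraction formula. \qed

\section{Proof of the main theorem}

\subsection{Statements}

Let $Y$ be any smooth cubic threefold and $X\to F$ any connected abelian \'etale cover. The first statement combines the two previous sections.

\begin{theorem}\label{thm:finite}
For every $\chi\ne1$ we have $\Alt^{28}V_\chi=0$, and the norm on $H(V_\chi)$ is the determinant of the Albert algebra.
\end{theorem}

The stabilizer $E_\chi\subset\GL(H(V_\chi))$ of this norm is the simply connected group $E_6$, acting by one of its two $27$-dimensional representations \cite[th.~7.3.2]{SV00}. Choose a set $\Xi$ of representatives for the nontrivial characters of $G$ up to inversion, and put
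\[ \bfG=\GSp(\rH^1(X))\times\prod_{\chi\in\Xi}E_\chi. \]
The cup product identifies $\rH^2(F)$ with $\Alt^2\rH^1(F)$ \cite[ch.~5, lemma~2.5]{Huy23}. Hence
\begin{equation}\label{eq:cohomology}
\rH^2(X)=\Alt^2\rH^1(X)\oplus\bigoplus_{\chi\ne1}H(V_\chi)(-1),\qquad\rH^3(X)\simeq\rH^1(X)(-1).
\end{equation}
We let $\bfG$ act on $\bbC(-1)$ through the similitude character, and on $H(V_{\bar\chi})$ through the dual of $H(V_\chi)$ when $\chi\in\Xi$ and $\bar\chi\ne\chi$. By \eqref{eq:cohomology} this defines an action of $\bfG$ on the cohomology of every power of $X$.

\begin{theorem}\label{thm:coniveau}
Let $W\subset\rH^*(X^m)$ be a $\bfG$-stable subspace of coniveau at least $c$.
\begin{enumerate}
\item The space $W$ vanishes on the complement of a closed algebraic subset of codimension $c$.\smallskip
\item If $W=H(M)$ for a direct summand $M$ of $\frh(X^m)$, then $\CH_i(M)=0$ for all $i<c$.
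\end{enumerate}
\end{theorem}

The last statement shows when every Hodge substructure is $\bfG$-stable. Let $n_0>2$ be the constant in the main theorem of \cite{KLM26}, which we recall in Section~\ref{sec:mt}.

\begin{theorem}\label{thm:mt}
If $Y$ is very general and $|G|$ has no prime factor less than $n_0$, then the Mumford--Tate group of $X$ satisfies $\MT(X)_\bbC=\bfG$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:finite}}

The Lefschetz standard conjecture holds for surfaces and is stable under products. In characteristic zero it implies that homological and numerical equivalence agree. So these equivalences agree on all powers of $X$ \cite{Kle68}.

We apply Theorem~\ref{thm:criterion} to the thick rigid tensor subcategory generated by $V=V_\chi$. Its objects have only even cohomology, so $H$ is a symmetric tensor functor from it to vector spaces. Theorem~\ref{thm:cubic} provides the cubic structure. By \eqref{eq:hodge} and Corollary~\ref{cor:field}(2), the norm on $H(V)$ is the determinant of the Albert algebra, which gives hypothesis (1).

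A morphism $u\colon V^{\otimes m}\to\one$ with $H(u)\ne0$ is not numerically trivial. This means that there is a morphism $v\colon\one\to V^{\otimes m}$ such that $u\circ v$ is a nonzero scalar, which gives hypothesis (2). \qed

\smallskip
Since $\frh(F)$ is finite-dimensional \cite{Lat17a,Dia16}, it follows that $\frh(X)$ is finite-dimensional, and so are all direct summands of the $\frh(X^m)$. By Kimura's nilpotence theorem \cite[prop.~7.5]{Kim05}, \cite[\S9]{AK02}, a homologically trivial endomorphism of such a summand is nilpotent.

\subsection{Proof of Theorem~\ref{thm:coniveau}}\label{sec:level}

By the standard conjectures for the powers of $X$ and Jannsen's theorem \cite{Jan92}, the homological motives generated by $\frh(X)$ and the Tate twists form a semisimple Tannakian category, after the usual change of signs. Let $G_X$ be its Tannaka group for the fiber functor $H$. This group is reductive, and a linear map between the realizations of two such motives is induced by a correspondence if and only if it commutes with $G_X$.

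The polarization of $\rH^1(X)$, the norms of the $V_\chi$, the dualities and the identifications \eqref{eq:cohomology} are all algebraic, and algebraic classes are Hodge classes. Therefore
\begin{equation}\label{eq:inclusions}
\MT(X)_\bbC\subset G_X\subset\bfG.
\end{equation}
In particular every representation of $\bfG$ has a decomposition into Hodge types. The special feature of our situation is the following.

\begin{lemma}\label{lem:level}
Put $U=H(V_\chi)$ for some $\chi\in\Xi$. Every irreducible representation of $E_\chi$ occurs, for some $\ell\ge0$, in a tensor product of $\ell$ copies of $U$ or $U^\vee$ and contains a nonzero vector of type $(\ell,-\ell)$. For the adjoint representation one has $\ell=2$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the cocharacter of $E_\chi$ which acts with weight $a$ on vectors of type $(a,-a)$. Choose a maximal torus and simple roots for which $\gamma$ is dominant. Then the largest weight of $\gamma$ on the representation of highest weight $\lambda$ is $\ell(\lambda)=\langle\lambda,\gamma\rangle$.

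In Bourbaki's numbering, and up to exchanging $U$ with $U^\vee$, the representations of highest weight $\varpi_1,\varpi_6,\varpi_3,\varpi_5,\varpi_4$ are
\[ U,\qquad U^\vee,\qquad\Alt^2U,\qquad\Alt^2U^\vee,\qquad\Alt^3U. \]
By \eqref{eq:hodge} the corresponding values of $\ell$ are $1,1,2,2,3$. The remaining fundamental representation is the adjoint one, of highest weight $\varpi_2$. It occurs in $U\otimes U^\vee$, so $\ell(\varpi_2)\le2$. Since $\alpha_2=2\varpi_2-\varpi_4$ and $\gamma$ is dominant, we also have $2\ell(\varpi_2)\ge3$. Hence $\ell(\varpi_2)=2$.

This proves the lemma for the fundamental representations. The general case follows because $\ell$ is additive and the representation of highest weight $\lambda+\lambda'$ occurs in the tensor product of those of highest weights $\lambda$ and $\lambda'$.
\end{proof}

The analogue for $\GSp_{10}$ is well known. Up to a Tate twist, every irreducible representation is the one generated by a highest weight vector in some $\rH^1(X)^{\otimes r}$, and this vector may be taken of type $(r,0)$.

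Now let $W'\subset W$ be an irreducible representation of $\bfG$. It is a tensor product of irreducible representations of the factors. As representations of $G_X$, both $U(-1)$ and $U^\vee(-1)$ occur in $\rH^2(X)$. So there are integers $k,m',c'$ such that $W'$ embeds $G_X$-equivariantly in $\rH^k(X^{m'})(-c')$ and contains a nonzero vector of type $(k+c',c')$. The hypothesis on coniveau gives $c'\ge c$.

The motive $\one(-1)$ is a summand of $\frh(X)$, so we can absorb the twist by $c'-c$ into a larger power of $X$. Summing over the constituents of $W$, we find a disjoint union $Z$ of powers of $X$ such that $W$ is a direct summand of $\rH^*(Z)(-c)$ as a representation of $G_X$. Hence there are morphisms of Chow motives
\[ \frh(X^m)\xrightarrow{\ \alpha\ }\frh(Z)(-c)\xrightarrow{\ \beta\ }\frh(X^m) \]
such that $H(\beta\alpha)$ is the identity on $W$.

(1) The correspondence $\beta$ is a cycle of dimension $2m-c$ on $Z\times X^m$. The projection of its support to $X^m$ has codimension at least $c$, and the image of $H(\beta)$ vanishes on the complement. This image contains $W$.

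(2) The endomorphism of $M$ induced by $\beta\alpha$ differs from the identity by a homologically trivial endomorphism, which is nilpotent. So it is invertible, and $M$ is a direct summand of $\frh(Z)(-c)$. Thus $\CH_i(M)$ is a summand of $\CH_{i-c}(Z)$, which is zero for $i<c$. \qed

\subsection{Proof of Theorem~\ref{thm:mt}}\label{sec:mt}

We use the following two assertions from the main theorem of \cite{KLM26}. Let $\pi\colon\mathscr F\to S$ be the family of Fano surfaces of a family of smooth cubic threefolds over a smooth base dominating the moduli space. Consider rank one local systems $\bbL$ of finite order on $\mathscr F$ whose restriction to a general fiber has order at least $n_0$. Then:
\begin{enumerate}[(i)]
\item the connected algebraic monodromy group of $R^2\pi_*\bbL$ is $E_6$ in a $27$-dimensional irreducible representation;\smallskip
\item if $R^2\pi_*\bbL_1\simeq R^2\pi_*\bbL_2$, then $\bbL_1$ and $\bbL_2$ have isomorphic restrictions to a general fiber.
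\end{enumerate}

Let $S$ be a connected finite \'etale cover of the space of smooth cubic forms over which $X\to F$ extends to a $G$-cover of $\mathscr F$. Such a cover exists: it suffices to trivialize enough torsion of the relative Albanese variety and to choose a translate of $\mathscr F$ on which triangles sum to zero. After passing to a further finite cover, we may assume that the algebraic monodromy group $\Pi$ of $\rH^*(X)$ is connected.

The group $\Pi$ is semisimple, and for very general $Y$ it is contained in $\MT(X)_\bbC$ \cite[prop.~7.5]{Del72}, \cite{And92}. Only countably many families are involved, so one notion of ``very general'' serves for all $X$. By \eqref{eq:inclusions},
\[ \Pi\subset\Sp_{10}\times\prod_{\chi\in\Xi}E_\chi. \]
Every nontrivial character of $G$ has order at least $n_0$. So $\Pi$ surjects onto each $E_\chi$ by (i), and it surjects onto $\Sp_{10}$ by \cite{Bea86}.

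Suppose that the inclusion is strict. By Goursat's lemma for products of simple Lie algebras, the Lie algebra of $\Pi$ then projects onto the graph of an isomorphism between two of the factors. These must be the Lie algebras of $E_\chi$ and $E_\psi$ for distinct $\chi,\psi\in\Xi$. Since $E_6$ has only two irreducible representations of dimension $27$, dual to each other, the $\Pi$-module $H(V_\psi)$ is isomorphic to $H(V_\chi)$ or to $H(V_{\bar\chi})$. By (ii) we get $\psi=\chi^{\pm1}$, contrary to the choice of $\Xi$.

So $\Pi$ is the derived group of $\bfG$. The Mumford--Tate group also contains the image of the weight cocharacter, which is the center of $\GSp_{10}$. Hence $\MT(X)_\bbC=\bfG$. \qed

\subsection{Proof of the main theorem}

Each statement to be proved can be checked after extending the coefficients from $\bbQ$ to $\bbC$.

(1) Write $\frh(X)=\frh(F)\oplus M$ with rational coefficients. Over $\bbC$ the motive $M$ is the sum of the $d-1$ motives $V_\chi(-1)$ with $\chi\ne1$. So $\Alt^{27(d-1)+1}M=0$ by Theorem~\ref{thm:finite}, and $\frh(F)$ is finite-dimensional.

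(2) Let $\frh^2(X)$ be the middle summand in Murre's decomposition \cite{Mur90}. Its group of zero-cycles is the Albanese kernel of $X$. The alternating sum in the statement therefore lies in $\CH_0(\Alt^m\frh^2(X))$. The realization $\Alt^m\rH^2(X)$ of this motive is $\bfG$-stable. For $m>p_g(X)$ it has no component of type $(2m,0)$ or $(0,2m)$, so its coniveau is at least one. Theorem~\ref{thm:coniveau}(2) shows that the group vanishes.

(3) and (4) By Theorem~\ref{thm:mt}, the complexification of any rational Hodge substructure of $\rH^*(X^m,\bbQ)$ is $\bfG$-stable. Both statements now follow from Theorem~\ref{thm:coniveau}.

(5) The degree $d$ is odd, so $\Xi$ has $(d-1)/2$ elements, and Theorem~\ref{thm:mt} gives the group. If $d>1$, then by Lemma~\ref{lem:level} the Lie algebra of $\MT(X)$ has a nonzero component of type $(2,-2)$. For a motive of abelian type, this Lie algebra is a subquotient of $\End(\rH^1(B))$ for an abelian variety $B$, so it has only the types $(1,-1)$, $(0,0)$ and $(-1,1)$. Hence $\frh(X)$ is not of abelian type. \qed

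\end{document}
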